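\documentclass[11pt]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\gO}{\mathcal{O}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Noether's problem for connected group schemes]
{Noether's problem for finite connected group schemes}
\author{Claude}
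\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that over every algebraically closed field of characteristic $p>0$
there is a finite connected group scheme, of order $p^6$ if $p\geq 5$, for
which Noether's problem has a negative answer. Its fields of invariants are
not retract rational, nor even separably unirational. As a consequence we find
solvable Lie algebras, and for odd $p$ also semisimple ones, whose Zassenhaus
varieties are not stably rational.
\end{abstract}

\maketitle

\section*{Introduction}
Noether's problem concerns the field of invariants $k(V)^G$ of a group $G$
acting linearly and generically freely on a vector space $V$. It asks if this
field is rational, or at least stably or retract rational. (Throughout, the
base field $k$ is algebraically closed.) For finite groups the answer is
negative. The first counterexamples are due to Saltman \cite{Sa}, and smaller
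ones to Bogomolov \cite{Bo}. They are detected by the unramified Brauer group.
Connected groups have proved much more resistant, see the survey \cite{CS}.

In characteristic $p>0$ there are group schemes which are both finite and
connected. The simplest are those of height one, which correspond to
restricted Lie algebras. For these, $k(V)^G$ consists of the rational
functions killed by a Lie algebra of linear vector fields. It then lies
between two rational fields
\[ k(V)^p \subseteq k(V)^G \subseteq k(V), \]
and both extensions are purely inseparable. Otabe \cite{Ot} has studied
Noether's problem in this setting. He proves retract rationality for several
types of finite connected group schemes, among them some simple ones coming
from generalized Witt algebras. The general problem is the following.
\begin{itemize}
\item Is $k(V)^G$ retract rational for every finite connected group scheme $G$?
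\end{itemize}

As far as we know this has been open in every characteristic. Our first main
result, Theorem \ref{Main}, answers it in the negative for all $p$. When
$p\geq 5$ the Lie algebra of our example has dimension six. It has a basis
$w_1,w_2,w_3,z_{12},z_{13},z_{23}$, where the $z_{ij}$ are central and
\[ [w_i,w_j]=z_{ij}, \qquad w_i^{[p]}=0, \qquad z_{ij}^{[p]}=z_{ij}. \]
We prove that the quotient of any generically free action of this group
scheme, linear or not, carries a nonzero differential form of degree three
which is regular on all smooth models. Such a quotient is therefore not
separably unirational. This cannot happen for a linear action of a smooth
group, since $k(V)$ is then separable over $k(V)^G$.

\medskip
A related problem comes from enveloping algebras. If $\fg$ is a finite
dimensional Lie algebra in characteristic $p$, then by Zassenhaus \cite{Za}
the algebra $U(\fg)$ is a finite module over its centre, and this centre is
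the coordinate ring of a normal variety. It is called the Zassenhaus variety
of $\fg$. Premet and Tange \cite{PT} answered a question of Alev by showing
that it is rational for $\mathfrak{gl}_n$, and for $\fsl_n$ when $p\nmid n$.
Tange \cite{Ta} extended this to Lie algebras of reductive groups, under mild
hypotheses. Rationality of this variety is the commutative part of the modular
Gelfand-Kirillov problem, for which see Bois \cite{Bois}.
\begin{itemize}
\item Is the Zassenhaus variety rational for every $\fg$?
\end{itemize}

Our second main result, Theorem \ref{Zass}, shows that it need not even be
stably rational. We give solvable examples for all $p$, of dimension $3p+6$
when $p\geq 5$, and semisimple examples for all odd $p$. The latter have no
solvable ideals but do not come from reductive groups.

\medskip
The proof draws on three older ideas. Like the groups of Saltman and
Bogomolov, our group scheme is a central extension of an elementary one, and
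the centre serves to force relations in the field of invariants. The use of
differential forms in characteristic $p$ as an obstruction to rationality is
that of Koll\'ar \cite{Ko} and Totaro \cite{To}. Finally we measure wild
ramification by the order of logarithmic poles, as Kato does in \cite{Kato}.
The new point is that our relations make the poles of certain $2$-forms
$da_i\wedge da_j$ so small, compared to those of the $da_i$, that
$da_1\wedge da_2\wedge da_3$ is left with no poles at all.

\medskip
In Section 1 we collect what we need about rationality, restricted Lie
algebras and the Cartier operator. In Section 2 we define the group schemes
and find the relations in their fields of invariants. In Section 3 we show
that these relations give a regular form, and deduce the first main result.
In Section 4 we turn to Zassenhaus varieties.

\section{Preliminaries}
This section fixes our terminology on fields and on actions of restricted Lie
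algebras, and describes closed $1$-forms. From now on $k$ has characteristic
$p>0$.

\subsection{Function fields}
By a function field we mean a finitely generated field extension of $k$. A
model of it is a variety with this field of rational functions.

\begin{defi}
A function field $L$ is
\begin{itemize}
\item[(i)] stably rational if some $L(t_1,\ldots,t_m)$ is purely
transcendental over $k$,
\item[(ii)] retract rational if the identity map of some model of $L$ factors
through an open subset of an affine space,
\item[(iii)] separably unirational if it has a separable extension of the form
$k(t_1,\ldots,t_N)$.
\end{itemize}
Here the $t_i$ are indeterminates.
\end{defi}

Condition (i) clearly implies (iii). So does (ii), because the retraction onto
the model has a section and is therefore generically smooth.

We write $\Omega^s_L$ for the differential forms of degree $s$ on $L$ over
$k$. Elements $a_1,\ldots,a_n$ of $L$ are $p$-independent if the monomials
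$a^\alpha$ with $0\leq\alpha_i<p$ are linearly independent over $L^p$, and
they are a $p$-basis if these monomials are a basis. This happens precisely
when the $da_i$ are linearly independent in $\Omega^1_L$, respectively a basis
of it. An extension $L\subseteq L'$ is separable precisely when
$L'\otimes_L\Omega^1_L\to\Omega^1_{L'}$ is injective. For these facts see
\cite[\S 26]{Ma}.

\subsection{Group schemes of height one}
Finite group schemes $G$ of height at most one are equivalent to finite
dimensional restricted Lie algebras $\fh$, see \cite[II, \S 7]{DG}. The
coordinate ring $k[G]$ is the dual of the restricted enveloping algebra
$u(\fh)$. It is a local ring of dimension $p^{\dim\fh}$ over $k$.

An action of $G$ on a function field $K$ amounts to a homomorphism of
restricted Lie algebras $\fh\to\Der_k K$, and $K^G$ is the subfield $K^\fh$
killed by $\fh$. We call the action {\em free} if a basis of $\fh$ gives
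derivations which are linearly independent over $K$. For a finite dimensional
restricted module $V$, the action on $k(V)$ is free if and only if some vector
of $V$ has zero stabilizer in $\fh$. This is what it means for $V$ to be
generically free. An example is $V=u(\fh)$, with the vector $1$.

We shall use two results of Jacobson. The first is his Galois correspondence
\cite[\S 8.16]{JaII}, which for a free action and a restricted subalgebra
$\fa\subseteq\fh$ gives
\begin{equation}\label{Degree}
[K:K^\fa]=p^{\dim\fa}.
\end{equation}
The second is his formula for the $p$'th power of a sum \cite[V.7]{JaL}. For a
derivation $w$ of $K$ and the operator of multiplication by $\theta\in K$ it
reads
\begin{equation}\label{Power}
(w+\theta)^p=w^p+\theta^p+w^{p-1}(\theta).
\end{equation}

\subsection{Closed forms and the Cartier operator}

\begin{lemma}\label{Poincare}
Let $E=L(x_1,\ldots,x_n)$ be an extension of degree $p^n$ with $x_l^p\in L$,
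and let $\partial_l$ be the $L$-derivation $\partial/\partial x_l$. If
$\theta_1,\ldots,\theta_n\in E$ satisfy $\partial_l\theta_m=\partial_m\theta_l$
for all $l,m$, then there are $F\in E$ and $g_1,\ldots,g_n\in L$ with
\[ \theta_l=\partial_lF+g_lx_l^{p-1}. \]
\end{lemma}

\begin{proof}
The de Rham complex of $E$ over $L$ is the tensor product of the complexes
$L(x_l)\to L(x_l)\,dx_l$. Each of these has kernel $L$, and cokernel spanned by
$x_l^{p-1}dx_l$. By the K\"unneth formula the forms $x_l^{p-1}dx_l$ span the
first cohomology.
\end{proof}

The Cartier operator $C$ of a function field $L$ is the additive map from
closed $1$-forms to $1$-forms which satisfies
\begin{equation}\label{Cartier}
C(db)=0,\qquad C(g^pa^{p-1}da)=g\,da
\end{equation}
for all $a,b,g\in L$, see \cite[Theorem 7.2]{Katz}. Let $y_1,\ldots,y_e$ be a
$p$-basis of $L$. Applying Lemma \ref{Poincare} to $L$ over $L^p$, we may write
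any closed form $\eta$ and its image as
\begin{equation}\label{Closed}
\eta=db+\sum_i h_i^p\,\frac{dy_i}{y_i},\qquad
C\eta=\sum_i h_i\,\frac{dy_i}{y_i},
\end{equation}
with $b,h_i\in L$. It follows that $C(g^p\eta)=g\,C\eta$, and that $C$ commutes
with the pullback of forms to any larger function field.

\section{A nilpotent group scheme of height one}
Here we introduce our examples, and show that each of their fields of
invariants contains $p$-independent elements satisfying special relations. We
fix an integer $n\geq 3$ and a power
\[ q=p^r\geq 5 \]
of $p$, and regard $\FF_q$ as a subfield of $k$.

\begin{defi}\label{Group}
Let $\fh=\fh(n,q)$ be the restricted Lie algebra with basis consisting of
$w_1,\ldots,w_n$ and central elements $z_{ij,s}$, for $1\leq i<j\leq n$ and
$s\in\ZZ/r\ZZ$, where
\[ [w_i,w_j]=z_{ij,0},\qquad w_i^{[p]}=0,\qquad z_{ij,s}^{[p]}=z_{ij,s+1}. \]
Let $G(n,q)$ be the corresponding group scheme of height one.
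\end{defi}

Since $(\ad y)^2=0$ for all $y\in\fh$, the values given on the basis do extend
to a unique $p$-map \cite[V.7]{JaL}. We write $z_{ij}$ for $z_{ij,0}$ and $\fz$
for the span of the $z_{ij,s}$. With $n=3$ and $q$ as small as possible, the
order of $G(n,q)$ is $p^6$ for $p\geq 5$, it is $3^9$ for $p=3$, and $2^{12}$
for $p=2$.

\begin{defi}
Elements $a_1,\ldots,a_n$ of a function field $L$ form a split family if for
all $i<j$ and all $c\in\FF_q$ there is a closed form $\eta\in\Omega^1_L$ with
\[ c\,a_i\,da_j=\eta-C\eta. \]
\end{defi}

A split family in $L$ is also a split family in any larger function field.

\begin{proposition}\label{Family}
Let $\fh(n,q)$ act freely on a function field $K$. Then $L=K^\fh$ contains a
split family $a_1,\ldots,a_n$ which is $p$-independent.
\end{proposition}

\begin{proof}
Put $E=K^\fz$. By (\ref{Degree}) we have $[K:E]=q^{\binom n2}$ and
$[E:L]=p^n$. There are three steps.

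\medskip
\noindent 1. {\em The elements $a_i$.} Let $\fa_j$ be spanned by $\fz$ and the
$w_i$ with $i\neq j$. This is a restricted ideal of codimension one. So $w_j$
acts on $K^{\fa_j}$, and by (\ref{Degree}) it does not act as zero. Since
$w_j^p=0$, there is $y\in K^{\fa_j}$ with $w_j(y)\neq 0$ and $w_j^2(y)=0$. Put
$x_j=y/w_j(y)$. Then $x_j\in E$ and
\[ w_i(x_j)=\delta_{ij}. \]
Applying the $w_i$ to a linear relation shows that the monomials $x^\alpha$
with $0\leq\alpha_i<p$ are linearly independent over $L$. They are thus a basis
of $E$, and $w_i$ acts on $E$ as $\partial/\partial x_i$. The elements
$a_i=x_i^p$ lie in $L$, and on taking $p$'th powers we see that they are
$p$-independent in $L$.

\medskip
\noindent 2. {\em Eigenvectors of the centre.} The $z_{ij}$ are commuting
$E$-linear operators on $K$ with $z_{ij}^q=z_{ij}$. So $K$ is the direct sum of
their joint eigenspaces, which are indexed by $\FF_q^{\binom n2}$. The ratio of
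two nonzero elements in one eigenspace lies in $E$, so each eigenspace has
dimension at most one over $E$. As $[K:E]=q^{\binom n2}$, none of them is zero.

Now fix $i<j$ and $c\in\FF_q$. Choose $t\neq 0$ in $K$ which satisfies
$z_{ij}(t)=ct$ and is killed by the other $z_{lm}$. Put $\theta_l=w_l(t)/t$.
This lies in $E$, since $w_l$ commutes with $\fz$. We have
\[ w_l(\theta_m)-w_m(\theta_l)=[w_l,w_m](t)/t, \]
and for $l<m$ this equals $c$ if $(l,m)=(i,j)$ and is zero otherwise. Hence
Lemma \ref{Poincare} applies to the elements $\theta_l-\delta_{lj}cx_i$, and
gives $F\in E$ and $g_l\in L$ with
\begin{equation}\label{Theta}
\theta_l=\delta_{lj}\,c\,x_i+w_l(F)+g_lx_l^{p-1}.
\end{equation}

\medskip
\noindent 3. {\em The relations.} The operator $w_l+\theta_l$ equals
$t^{-1}\circ w_l\circ t$, so its $p$'th power is zero. By (\ref{Power}) this
means that $\theta_l^p=-w_l^{p-1}(\theta_l)$. The operator $w_l^{p-1}$ kills
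the first two terms on the right of (\ref{Theta}), and takes the third to
$(p-1)!\,g_l=-g_l$. So $\theta_l^p=g_l$, and the $p$'th power of (\ref{Theta})
is the following equation in $L$:
\begin{equation}\label{Gl}
g_l=\delta_{lj}\,c^pa_i+w_l(F)^p+g_l^pa_l^{p-1}.
\end{equation}
Write $F=\sum_\alpha F_\alpha x^\alpha$ with $F_\alpha\in L$, and let
$b=F^p=\sum_\alpha F_\alpha^pa^\alpha$. In $\Omega^1_L$ we then have
$db=\sum_l w_l(F)^p\,da_l$. The form
\[ \xi=db+\sum_l g_l^pa_l^{p-1}\,da_l \]
is closed, and $C\xi=\sum_l g_l\,da_l$ by (\ref{Cartier}). Multiplying
(\ref{Gl}) by $da_l$ and summing over $l$ gives
\[ C\xi=c^pa_i\,da_j+\xi. \]
Thus $c^pa_i\,da_j=\eta-C\eta$ for $\eta=-\xi$. Since $c^p$ runs through
$\FF_q$ when $c$ does, the family is split.
\end{proof}

\section{A regular form of degree three}
Most of this section is devoted to the theorem below, which makes no reference
to group schemes. The application to Noether's problem is given at the end.

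\begin{theorem}\label{Regular}
Let $a_1,a_2,a_3$ be a split family in a function field $L$. Then the form
$da_1\wedge da_2\wedge da_3$ is regular on every smooth model of $L$.
\end{theorem}

\subsection{Logarithmic orders}
Let $Y$ be a prime divisor on a smooth model of $L$, with local ring $\gO$ and
valuation $v$. Let $y_1$ be a uniformizer, and let $y_2,\ldots,y_e$ be units of
$\gO$ whose residues are a separating transcendence basis of $k(Y)$ over $k$.
These residues are then a $p$-basis of $k(Y)$. The $dy_i$ are a basis of
$\Omega^1_{\gO/k}$, so the $y_i$ are a $p$-basis of $L$.

Each $f\in L$ has a unique expansion $f=\sum_\alpha f_\alpha^p\,y^\alpha$ with
$f_\alpha\in L$ and $0\leq\alpha_i<p$, and
\begin{equation}\label{Val}
v(f)=\min_\alpha\,\bigl(p\,v(f_\alpha)+\alpha_1\bigr).
\end{equation}
Indeed the terms of least valuation all have the same $\alpha_1$, and they
cannot cancel because the residues of $y_2,\ldots,y_e$ are $p$-independent. We
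also have
\begin{equation}\label{Diff}
df=\sum_i\Bigl(\sum_\alpha\alpha_if_\alpha^p\,y^\alpha\Bigr)\frac{dy_i}{y_i}.
\end{equation}

The exterior products of the $dy_i/y_i$ are a basis of $\Omega^s_L$. For a form
$\omega$ we let $v(\omega)$ be the least valuation of its coefficients in this
basis, with $v(0)=\infty$. If $v(\omega)>0$, all the coefficients are divisible
by $y_1$, and so $\omega$ is regular along $Y$.

\begin{lemma}\label{Order}
The order $v$ has the following properties.

a. $v(d\omega)\geq v(\omega)$ for every form $\omega$.

b. For every $a\in L$ there is $b\in L$ with $v(a-b^p)=v(da)$.

c. $v(C\eta)\geq v(\eta)/p$ for every closed $1$-form $\eta$.
\end{lemma}

\begin{proof}
By (\ref{Val}) and (\ref{Diff}), $v(df)$ is the minimum of
$p\,v(f_\alpha)+\alpha_1$ over all $\alpha\neq 0$. That is,
\[ v(df)=v(f-f_0^p)\geq v(f). \]
This proves b. It also proves a., because the basis forms are closed.

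For c. write $\eta$ as in (\ref{Closed}). By (\ref{Diff}) the expansions of the
coefficients of $db$ have no term with $\alpha=0$. So $h_i^p$ is the term with
$\alpha=0$ in the coefficient of $dy_i/y_i$ in $\eta$. Now (\ref{Val}) gives
$p\,v(h_i)\geq v(\eta)$.
\end{proof}

\begin{lemma}\label{Small}
Let $\beta\in\Omega^1_L$, and suppose that for each $c\in\FF_q$ there is a
closed form $\eta$ with $c\beta=\eta-C\eta$. If $v(\beta)\geq -m$ where
$m\geq 0$, then $v(d\beta)\geq -m/q$.
\end{lemma}

\begin{proof}
By choosing $\eta=\eta(c)$ on a basis of $\FF_q$ over $\FF_p$ and extending
additively, we may assume that it is $\FF_p$-linear in $c$. The maps
$c\mapsto c^{p^s}$ for $s\in\ZZ/r\ZZ$ are a $k$-basis of the $\FF_p$-linear
maps $\FF_q\to k$. So there are closed forms $\eta_s$ with
$\eta(c)=\sum_s c^{p^s}\eta_s$. Since $C(c^{p^{s+1}}\eta_{s+1})
=c^{p^s}C\eta_{s+1}$, we get
\[ c\beta=\sum_{s\in\ZZ/r\ZZ}c^{p^s}(\eta_s-C\eta_{s+1}) \]
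for all $c\in\FF_q$. Comparing coefficients gives
\[ \beta=\eta_0-C\eta_1,\qquad \eta_s=C\eta_{s+1}\quad\text{for } s\neq 0. \]
Thus $\gamma=C\eta_1$ is obtained from $\eta_0$ by applying $C$ a total of $r$
times, each time to a closed form. By Lemma \ref{Order}.c we have
$v(\gamma)\geq v(\eta_0)/q$.

If $v(\eta_0)<0$, then $v(\gamma)>v(\eta_0)$, and so
$v(\eta_0)=v(\beta)\geq -m$. If $v(\eta_0)\geq 0$, then $v(\eta_0)\geq -m$ holds
as well. In both cases $v(\gamma)\geq -m/q$. As $\eta_0$ is closed we have
$d\beta=-d\gamma$, and Lemma \ref{Order}.a finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Regular}]
Put $\omega=da_1\wedge da_2\wedge da_3$, which we may assume is nonzero. On a
smooth variety it suffices to prove regularity along each prime divisor $Y$, so
let $v$ be as above.

Replacing $a_i$ by $a_i-b^p$ does not change $da_i$. It changes $c\,a_i\,da_j$
by the exact form $-d(c\,b^pa_j)$, and an exact form $\eta$ equals
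$\eta-C\eta$. So the family remains split. By Lemma \ref{Order}.b we may
therefore assume that $v(a_i)=v(da_i)$ for each $i$. Let $-\nu$ be the least of
these three numbers. If $\nu\leq 0$, the $a_i$ lie in $\gO$ and $\omega$ is
regular along $Y$.

Suppose $\nu>0$. We have $v(a_i\,da_j)\geq -2\nu$, so Lemma \ref{Small} gives
\begin{equation}\label{Two}
v(da_i\wedge da_j)\geq -2\nu/q
\end{equation}
for all $i<j$. These inequalities are symmetric in the three indices, so we may
assume that $v(da_1)=-\nu$. Then $\epsilon_1=y_1^\nu\,da_1$ is part of a basis
$\epsilon_1,\ldots,\epsilon_e$ of the free $\gO$-module generated by the
$dy_i/y_i$, and $v$ may equally well be computed in this basis. For $j=2,3$
write
\[ da_j=f_j\,\epsilon_1+\rho_j, \]
where $f_j\in L$ and $\rho_j$ is an $L$-linear combination of
$\epsilon_2,\ldots,\epsilon_e$. Then $v(da_1\wedge da_j)=-\nu+v(\rho_j)$, and
(\ref{Two}) gives $v(\rho_j)\geq\nu-2\nu/q$. Since
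$\omega=da_1\wedge\rho_2\wedge\rho_3$ we obtain
\[ v(\omega)\geq -\nu+2\Bigl(\nu-\frac{2\nu}{q}\Bigr)
=\nu\Bigl(1-\frac 4q\Bigr). \]
This is positive because $q\geq 5$. So $\omega$ is regular along $Y$ in this
case too.
\end{proof}

\subsection{Fields of invariants}
We can now prove our first main result.

\begin{theorem}\label{Main}
Let $G=G(n,q)$ act freely on a function field $K$. Then $K^G$ is not separably
unirational. In particular, if $V$ is any generically free representation of
$G$, then $k(V)^G$ is neither stably rational nor retract rational.
\end{theorem}

\begin{proof}
Let $a_1,\ldots,a_n$ be the family in $L=K^G$ given by Proposition
\ref{Family}. Suppose $L'=k(t_1,\ldots,t_N)$ is a separable extension of $L$.
The $da_i$ are linearly independent in $\Omega^1_L$, and hence in
$\Omega^1_{L'}$. So $da_1\wedge da_2\wedge da_3$ is nonzero in $\Omega^3_{L'}$.
The family is still split in $L'$, so by Theorem \ref{Regular} this form is
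regular on $\PP^N$. This is impossible, as $H^0(\PP^N,\Omega^3)=0$.
\end{proof}

Two function fields are stably isomorphic if they become isomorphic over $k$
after adjoining finitely many indeterminates to each.

\begin{corollary}
For each $n\geq 3$ let $L_n$ be the field of invariants of a generically free
representation of $G(n,q)$. These fields fall into infinitely many stable
isomorphism classes.
\end{corollary}

\begin{proof}
Fix a function field $L$, and let $X$ be the smooth locus of a normal
projective model of $L$. Its complement has codimension at least two, so
$H^0(X,\Omega^3)$ is finite dimensional. If $L_n$ is stably isomorphic to $L$,
the function field of some $X\times\PP^N$ is a separable extension of $L_n$. By
Proposition \ref{Family} and Theorem \ref{Regular}, the forms
$da_i\wedge da_j\wedge da_l$ with $i<j<l$ are then linearly independent
elements of
\[ H^0(X\times\PP^N,\Omega^3)=H^0(X,\Omega^3). \]
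This bounds $\binom n3$. So each class contains only finitely many of the
$L_n$.
\end{proof}

\begin{remark}
Theorem \ref{Main} also applies to nonlinear actions. For instance, if
$G=G(n,q)$ is embedded in a smooth connected group $H$, such as $GL_N$, then
the homogeneous space $H/G$ is not stably rational. Also, no $G$-torsor over a
field $k(t_1,\ldots,t_N)$ is the spectrum of a field.
\end{remark}

\begin{remark}\label{Rep}
For $p\geq 5$ the group scheme $G(3,p)$ has a generically free representation
of dimension $3p$. For $i<j$ let $V_{ij}=k[x]/(x^p)$. Let $w_i$ act on it as
$d/dx$, let $w_j$ act as multiplication by $x$, let $z_{ij}$ act as the
identity, and let the other three basis elements act as zero. This is a
restricted module. The elements $w_i,w_j,z_{ij}$ take $x$ to the independent
vectors $1,x^2,x$. So the vector $(x,x,x)$ in
$V_{12}\oplus V_{13}\oplus V_{23}$ has zero stabilizer.
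\end{remark}

\section{Zassenhaus varieties which are not stably rational}
In this section we realize function fields of Zassenhaus varieties as fields of
invariants of $\fh=\fh(n,q)$. For a finite dimensional Lie algebra $\fg$, let
$D(\fg)$ be the division ring of fractions of $U(\fg)$ and let $Q(\fg)$ be its
centre. Since $U(\fg)$ is finite over its centre, $Q(\fg)$ is the function
field of the Zassenhaus variety \cite{Za}.

\begin{lemma}\label{Centre}
Let $\fg=\fn\rtimes\fh$ be a finite dimensional semidirect product. Let $M$ be
a finite dimensional subspace of the centre of $U(\fn)$, stable under $\ad\fh$,
such that
\begin{itemize}
\item[1.] a basis of $M$ is algebraically independent over $k$,
\item[2.] $M$ is a restricted $\fh$-module whose dual is generically free.
\end{itemize}
Then $Q(\fg)$ is not separably unirational.
\end{lemma}

\begin{proof}
The elements of $M$ and $Q(\fg)$ commute with each other, so they generate a
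function field $K$ inside $D(\fg)$. It is stable under $\ad\fh$. For $y\in\fh$
the derivation $(\ad y)^p-\ad(y^{[p]})$ of $K$ vanishes on $Q(\fg)$ and on $M$,
so it is zero. We thus have an action of $\fh$ on $K$. By 1. the subfield
generated by $M$ over $k$ is the field of rational functions on $M^*$. By 2.
the action on this subfield is free, and hence so is the action on $K$.

All elements of $K$ commute with $\fn$. Those of $K^\fh$ then commute with
$\fg$, and so $K^\fh=Q(\fg)$. The claim now follows from Theorem \ref{Main}.
\end{proof}

Recall that a Lie algebra is semisimple if it has no nonzero solvable ideal.
The semisimple algebras in our second main result are of the kind described by
Block \cite{Bl}, and the central elements we use for them are quadratic
invariants like those of Takiff \cite{Tak}.

\begin{theorem}\label{Zass}
Let $\fh=\fh(n,q)$ and $G=G(n,q)$. For the following Lie algebras $\fg$ the
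field $Q(\fg)$ is not separably unirational, and so is neither stably rational
nor retract rational.

1. $\fg=V^*\rtimes\fh$, where $V$ is a generically free representation of $G$
and $V^*$ is an abelian ideal. This Lie algebra is solvable. For $p\geq 5$ it
can be taken of dimension $3p+6$.

2. $\fg=\fsl_2(k[G])\rtimes\fh$, where $p$ is odd and $\fh$ acts on the matrix
entries. This Lie algebra is semisimple.
\end{theorem}

\begin{proof}
1. Lemma \ref{Centre} applies with $M=\fn=V^*$. Solvability is clear since
$\fh$ is nilpotent. The dimension $3p+6$ is obtained from $\fh(3,p)$ and the
representation in Remark \ref{Rep}.

\medskip
2. Write $R=k[G]=u(\fh)^*$ and $\fn=\fsl_2(R)$. The Lie algebra $\fh$ acts on
$R$ by the derivations $(y\cdot f)(u)=f(uy)$. Evaluation at a nonzero right
integral of $u(\fh)$ is a linear form $\lambda$ on $R$ which vanishes on
$\fh\cdot R$. By the theorem of Larson and Sweedler \cite{LS}, the pairing
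$\lambda(fg)$ on $R$ is nondegenerate. As $p$ is odd,
\[ \langle X,Y\rangle=\lambda(\tr XY) \]
is then a nondegenerate symmetric form on $\fn$, invariant under $\fg$. It
gives a homomorphism of $\fg$-modules
\[ \End_k(\fn)\cong\fn\otimes_k\fn\longrightarrow U(\fn). \]
For $f\in R$ let $c_f$ be the image of the endomorphism $X\mapsto fX$. This
endomorphism commutes with $\ad\fn$, so $c_f$ is central in $U(\fn)$. For
$y\in\fh$ we have $[y,c_f]=c_{y\cdot f}$. Let $M$ be the space of all the
$c_f$.

Identify $\fn$ with its dual by the form. The symbol of $c_f$ in degree two is
then the quadratic function $X\mapsto\lambda(f\tr X^2)$. The map
$X\mapsto\tr X^2$ from $\fn$ to $R$ is surjective, since
\[ \tr\begin{bmatrix}0&1\\ g&0\end{bmatrix}^2=2g. \]
When $f$ runs through a basis of $R$, the symbols are the pullbacks along this
map of a system of linear coordinates on $R$. So they are algebraically
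independent, and by the Poincar\'e-Birkhoff-Witt theorem the $c_f$ are as well.
In particular $M\cong R$ as an $\fh$-module. The vector $1$ in
$R^*=u(\fh)$ has zero stabilizer, so Lemma \ref{Centre} applies.

It remains to see that $\fg$ is semisimple. Let $I$ be a nonzero ideal. If
$X+y$ centralizes $\fn$, with $X\in\fn$ and $y\in\fh$, then bracketing with
$\fsl_2(k)$ gives $X=0$, and then $y=0$ since $\fh$ acts faithfully on $R$.
Hence $[I,\fn]$ is nonzero, and so is $I\cap\fn$. The adjoint representation of
$\fsl_2(k)$ is irreducible, so $I\cap\fn=\fsl_2(k)\otimes J$ for a subspace $J$
of $R$. As $\fsl_2(k)$ is perfect, $J$ is an ideal of $R$, and it is stable
under $\fh$. Take $f\neq 0$ in $J$ and $u\in u(\fh)$ with $f(u)\neq 0$. Then
$u\cdot f$ lies in $J$ and does not vanish at $1$, so it is a unit of the local
ring $R$. Therefore $I$ contains the perfect Lie algebra $\fn$, and is not
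solvable.
\end{proof}

The group schemes in Theorem \ref{Main} are nilpotent, and the Lie algebras in
Theorem \ref{Zass} have $\fh$ as a quotient. Our examples thus leave the simple
case untouched.

\medskip
\noindent{\bf Question.}
Is there a simple Lie algebra whose Zassenhaus variety is not stably rational?
Is there a simple group scheme of height one whose fields of invariants are not
retract rational?

\end{document}
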